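\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\renewcommand\AA{{\mathfrak A}}
\newcommand\FF{{\mathfrak F}}
\newcommand\II{{\mathfrak I}}
\newcommand\JJ{{\mathfrak J}}
\newcommand\KK{{\mathfrak K}}
\newcommand\RR{{\mathfrak R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\at{\mathbin{@}}
\DeclareMathOperator\End{End}
\DeclareMathOperator\diag{diag}
\DeclareMathOperator\trdeg{trdeg}
\DeclareMathOperator\sgn{sgn}

\begin{document}
\title{Nil Branch Rings of Quadratic Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  We study algebras defined by a sequence of matrix recursions. Over
  every countable field, and for every $\delta>0$, this yields a graded
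  algebra on two generators which
  \begin{itemize}
  \item is nil, as are all its matrix rings;
  \item has dimension between $n+1$ and $(2+\delta)n$ in each degree
    $n\ge1$, so that its growth is exactly quadratic;
  \item is just-infinite and prime;
  \item contains full matrix rings of arbitrarily large size as ideals
    of finite codimension.
  \end{itemize}
  This answers a question of Lenagan, Smoktunowicz and Young. Over
  uncountable fields we reach quadratic growth up to an arbitrarily
  slowly growing factor.
\end{abstract}
\maketitle

\section{Introduction}

An infinite-dimensional, finitely generated nil algebra cannot grow
more slowly than a polynomial ring in two variables: by
Bergman~\cite{KL} and Small, Stafford and Warfield~\cite{SSW} it would
satisfy a polynomial identity, and would then be nilpotent. In this
paper we show that, over countable fields, quadratic growth does occur.

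Our starting point is Bartholdi's theory of branch
algebras~\cite{B}, which contain matrix rings over their own ideals
with finite codimension. His main theorem describes an algebra attached
to the Grigorchuk group, which is just-infinite, prime and of quadratic
growth. It also asserts that the augmentation ideal is Jacobson
radical, though not nil, over algebraic extensions of $\mathbb F_2$,
and that the algebra is primitive over the other fields of
characteristic $2$. The claim about the radical was withdrawn
in~\cite{SB}. There Smoktunowicz and Bartholdi construct radical,
non-nil algebras of growth at most $Cn^2\log^3n$ over countable fields,
and leave quadratic growth open. Smoktunowicz and Young~\cite{SY}
obtained radical algebras of quadratic growth over countable
algebraically closed fields; these were not shown to be nil.

As for nil algebras, Golod's examples~\cite{Go} grow exponentially.
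Over countable fields, Lenagan and Smoktunowicz~\cite{LS} reached
Gelfand-Kirillov dimension at most $20$, and Lenagan, Smoktunowicz and
Young~\cite{LSY} at most $3$. Recently Zheng~\cite{Z}, whose work we
know through the account in~\cite{Gu}, reached dimension $2$ over every
field. Gubarev~\cite{Gu} gave a second construction, with growth
$n^{2+o(1)}$. The concluding remarks of~\cite{LSY} ask whether a
finitely generated nil algebra of \emph{quadratic growth}, graded or
not, must be finite-dimensional, and propose trying to prove that it
must. The answer is negative.

\begin{thm}\label{thm:main}
  Let $\Bbbk$ be a countable field, let $\delta>0$, and let
  $e\in\{0,1\}$. There is a graded $\Bbbk$-algebra
  $\AA=\Bbbk\oplus\varpi$, generated by two elements of degree $1$,
  with the following properties.
  \begin{enumerate}
  \item Its homogeneous components satisfy
    $n+1\le\dim\AA(n)\le(2+\delta)n$ for all $n\ge1$.
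  \item There are algebras $\AA=\AA_0,\AA_1,\dots$, ideals
    $\KK_k\le\AA_k$ of finite codimension, integers $d_k\ge2$, and
    embeddings $\psi_k:\AA_k\to M_{d_k}(\AA_{k+1})$ with
    $M_{d_k}(\KK_{k+1})\le\psi_k(\KK_k)$.
  \item For every field extension $L/\Bbbk$, the algebra $\AA\otimes L$
    is just-infinite and prime, and is not PI.
  \item If $\trdeg_\Bbbk L<e$, then $M_r(\varpi\otimes L)$ is nil for
    all $r$.

    \noindent If $\trdeg_\Bbbk L=e$, then $\varpi\otimes L$ is Jacobson
    radical but not nil, and $\AA\otimes L$ has a transcendental unit.

    \noindent If $\trdeg_\Bbbk L>e$, then $\AA\otimes L$ is primitive.
  \item If $\Bbbk$ is computable, for instance a prime field, then
    $\AA$ has decidable word problem, so is recursively presented.
  \end{enumerate}
\end{thm}

\noindent The case $e=0$ realizes, in every characteristic, the
dichotomy stated in~\cite{B}, and solves the problem on quadratic
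growth left in~\cite{SB}. The case $e=1$ gives:

\begin{cor}
  Over every countable field there is a two-generated,
  infinite-dimensional, graded nil algebra of quadratic growth. It may
  be taken just-infinite and prime, with all its matrix rings nil.
\end{cor}

Without countability we fall short of quadratic growth, but by as
little as we wish. The next statement adds a branch structure and an
arbitrarily small loss to the dimension-two result of~\cite{Z,Gu}.

\begin{thm}\label{thm:all}
  Let $\Bbbk$ be any field, and let $\omega$ be a positive,
  non-decreasing, unbounded function. There is a graded algebra
  $\AA=\Bbbk\oplus\varpi$, generated by two elements of degree $1$ and
  satisfying {\rm(2)} and {\rm(3)} above, such that
  $M_r(\varpi\otimes L)$ is nil for all $r$ and all $L/\Bbbk$, and
  $\dim\AA(n)=O(n\,\omega(n))$. Moreover
  $\sum_{i\le n}\dim\AA(i)\le2n^2$ for infinitely many $n$.
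\end{thm}

We do not know whether $\omega$ can be removed over uncountable fields.
Note also that we give up one feature of~\cite{B}: our recursion changes
from level to level, as for the groups $G_\omega$ of~\cite{Gr}, so
$\KK_{k+1}$ need not be isomorphic to $\KK_k$. Over finite fields this
is unavoidable in our setting, see Proposition~\ref{prop:periodic}.

Here is the idea. To make an element nilpotent, one must find a
non-commutative polynomial vanishing on a \emph{curve} of pairs of
matrices $(\xi,\eta)$. On a curve, any three eigenvalues of $\xi$
satisfy a homogeneous equation. Hence there is a relation
$\sum c_{ijl}\,\xi^i\eta\,\xi^{G+j}\eta\,\xi^l=0$, valid for \emph{all}
$G$. If $G$ is large, almost every interval of the corresponding
polynomial, padded with powers of the first variable, sees either at
most one occurrence of the second variable or the polynomial as a
whole. The cost in growth is then independent of the curve.

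Several other ingredients are borrowed. Treating countably many
conditions one at a time, at widely separated scales, comes
from~\cite{LS}. The passage from elements to matrices of linear forms is
Smoktunowicz's lemma, which appears in~\cite{B}. Proving nillity by
evaluating recursively defined polynomials on matrices is the method
of~\cite{Z,Gu}, and the use of alternating polynomials
in~\S\ref{ss:all} follows~\cite{Gu}. The proof of just-infiniteness
follows~\cite{B}.

\subsection{Plan}
Section~\ref{sec:algebras} attaches an algebra to a sequence of
polynomials. It establishes the branch structure, estimates the growth,
and translates nillity into a question on iteration of matrices.
Section~\ref{sec:examples} chooses the polynomials.

\subsection{Notation}
We write $\FF=\Bbbk\langle x,y\rangle$, and $\varepsilon$ for the
constant term. The degree-$n$ part of a graded algebra $\AA$ is
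$\AA(n)$. The coefficient of a word $w$ in $h\in\FF$ is
$\langle h,w\rangle$, and $w$ is a \emph{monomial of} $h$ if this
coefficient is non-zero. For a word $u$ we set
$h\at u=\sum_w\langle h,uw\rangle w$. We put $\bar x=y$ and $\bar y=x$.
Operators act on the right. Radical means Jacobson radical; we use
freely that ideals of, and matrix rings over, radical rings are radical.

\section{Algebras}\label{sec:algebras}
In this section $\Bbbk$ is an arbitrary field.

\subsection{Decomposition}
A \emph{pattern} is a polynomial $g=x^Hfx^H$, in which the \emph{core}
$f$ is non-zero and homogeneous of degree $\ell\ge2$, every monomial of
$f$ contains $y$, and $H\ge\ell$. Set $q=\deg g+1=2H+\ell+1$ and
\[E_i=\operatorname{span}\{g\at u:\,|u|=i\}\quad(0\le i<q),\qquad
E=\bigoplus_iE_i,\qquad d=\dim E\ge q.\]
This is the usual minimal linear representation of $g$. We fix a basis
of each $E_i$, taking $g$ for $E_0=\Bbbk g$ and $1$ for $E_{q-1}=\Bbbk$.
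For a letter $z$, the operator $\partial_z:h\mapsto h\at z$ maps $E_i$
to $E_{i+1}$ and kills $E_{q-1}$. Let $\tau\in\End E$ send $1$ to $g$
and kill the $E_i$ with $i<q-1$. The \emph{decomposition} attached to
$g$ is the homomorphism
\[\psi:\FF\to\End(E)\otimes\FF=M_d(\FF),\qquad
\psi(z)=\partial_z\otimes1+\tau\otimes\bar z\quad(z\in\{x,y\}).\]
We view its values as $q\times q$ block matrices.

\begin{lem}\label{lem:block}
  Let $w$ be a word of length $n$, let $0\le i<q$, and write
  $i+n=sq+j$ with $0\le j<q$. Row $i$ of $\psi(w)$ vanishes outside the
  block $(i,j)$. If $s=0$, this block is $(h\mapsto h\at w)\otimes1$.
  If $s\ge1$, write $w=uz_1w_1z_2\cdots w_{s-1}z_sv$ with letters $z_t$
  and $|u|=q-1-i$, $|w_t|=q-1$, $|v|=j$; the block is then
  \[\langle g,w_1\rangle\cdots\langle g,w_{s-1}\rangle\,
  \big(h\mapsto\langle h,u\rangle\,g\at v\big)\otimes\bar z_1\cdots\bar z_s.\]
\end{lem}
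\begin{proof}
  A letter $z$ acts on $E_{q-1}$ by $\tau\otimes\bar z$, and on the
  other $E_i$ by $\partial_z\otimes1$.
\end{proof}

Fix now a sequence of patterns $g_0,g_1,\dots$, with associated data
$f_k,\ell_k,H_k,q_k,d_k,\psi_k$. Set $N_k=q_0\cdots q_{k-1}$ and
$m_k=d_0\cdots d_{k-1}$. Applying maps entrywise, define
\[\II_k=\{a\in\FF:\,\varepsilon\psi_{l-1}\cdots\psi_k(a)=0\text{ for all }l\ge k\},
\qquad\AA_k=\FF/\II_k,\]
where the condition for $l=k$ reads $\varepsilon(a)=0$. Let $\varpi_k$
be the ideal of $\AA_k$ generated by $x,y$, and write $\AA=\AA_0$ and
$\varpi=\varpi_0$. The $(0,0)$ entry of $\psi_k(a)$ has constant term
$\varepsilon(a)$. Hence $\II_k=\psi_k^{-1}M_{d_k}(\II_{k+1})$, and we
obtain embeddings
\[\psi_k:\AA_k\to M_{d_k}(\AA_{k+1}),\qquad
\psi^k=\psi_{k-1}\cdots\psi_0:\AA\to M_{m_k}(\AA_k).\]

The rows and columns of $\psi^k(a)$ are indexed by tuples of basis
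vectors. If the $t$th vector lies in $E_{i_t}$, for $0\le t<k$, we say
that the tuple has \emph{phase} $p=\sum_ti_tN_t\in\{0,\dots,N_k-1\}$.
Lemma~\ref{lem:block} and induction on $k$ give the following rule, for
$a\in\FF(n)$:
\begin{equation}\label{eq:degree}
  \parbox{0.85\textwidth}{an entry of $\psi^k(a)$ with row phase $p$ and
  column phase $p'$ vanishes unless $p+n=sN_k+p'$ for an integer $s$,
  and it is then homogeneous of degree $s$.}
\end{equation}
In particular the constant term of that entry only involves the
component of degree $p'-p$ of an element of $\FF$, so $\AA$ is graded.
Whatever we prove for $\AA$ holds for $\AA_k$, by shifting the sequence.
It also holds for $\AA\otimes L$, which is the algebra defined by the
same patterns over the extension field $L$.

\begin{lem}\label{lem:infinite}
  The elements $1,x,y$ are linearly independent in $\AA_k$, and
  $\varpi_k$ is not nilpotent.
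\end{lem}
\begin{proof}
  We have $\varepsilon\psi_k(z)=\partial_z$. These two operators are
  independent, because $g_k\at y=0\neq g_k\at x$ and $\partial_y\neq0$.
  Let $u$ be a monomial of $g_k$. If $z_1\cdots z_s$ is non-zero in
  $\AA_{k+1}$, then $u\bar z_1\cdots u\bar z_s$ is non-zero in $\AA_k$,
  as its $(0,0)$ entry shows. Starting from $x\in\AA_l$ with $l$ large,
  we get arbitrarily long non-zero words in $\AA_k$.
\end{proof}

\subsection{Branchness}
Set $\KK_k=\varpi_k\,y\,\varpi_k$.

\begin{prop}\label{prop:branch}
  We have $\varpi_k^{2q_k+2}\le\KK_k$ and
  $M_{d_k}(\KK_{k+1})\le\psi_k(\KK_k)$.
\end{prop}
\begin{proof}
  Write $g=g_k$, $q=q_k$, and so on. Since $\langle g,x^{q-1}\rangle=0$,
  Lemma~\ref{lem:block} gives $x^{2q}=0$. This proves the first claim.

  Among the monomials of $g$, let $u_-$ have the longest final run of
  $x$'s, of length $\alpha$, and let $u_+$ have the longest initial run,
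  of length $\beta$. Set $w=u_-xu_+$; it contains
  $yx^{\alpha+1+\beta}y$. Suppose that row $i$ of $\psi(w)$ is non-zero.
  By Lemma~\ref{lem:block}, the word $w$ occurs, after the first $i$
  letters, in some $w_0z_1w_1z_2w_2$ with monomials $w_t$ of $g$ and
  letters $z_t$. Consider a run of $x$'s between two $y$'s in this last
  word. If it avoids $z_1,z_2$, its length is at most
  $\max\{\alpha,\beta\}$, because $\alpha\ge H\ge\ell$. If it contains
  $z_t$, its length is at most $\alpha+1+\beta$, with equality only if
  $z_t$ is its $(\alpha+1)$th letter. So the middle letter of $w$ is
  $z_1$ or $z_2$. As $i<q$, this forces $i=0$.

  Take now non-empty words $a=a_1\cdots a_r$ and $b=b_1\cdots b_t$, and
  words $u,v$ of length less than $q$. The word
  \[w'=u\,\bar a_1u_-\bar a_2\cdots u_-\bar a_r\;w\;
  \bar b_1u_-\bar b_2\cdots u_-\bar b_t\,v\]
  belongs to $\KK_k$. By the previous paragraph, $\psi(w')$ vanishes
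  outside row $i=q-1-|u|$. Its block $(i,|v|)$ is a non-zero multiple of
  \[\big(h\mapsto\langle h,u\rangle\,g\at v\big)\otimes ayb.\]
  As $u,v$ vary, these operators span $\End E$; and the words $ayb$
  span $\KK_{k+1}$.
\end{proof}

\subsection{Algebraic properties}
\begin{thm}\label{thm:ji}
  Every non-zero ideal of $\AA$ contains a power of $\varpi$. The
  algebra $\AA$ is just-infinite and prime, and is not PI. If $\varpi$
  is not radical, then $\AA$ is primitive.
\end{thm}
\begin{proof}
  Let $\JJ$ be an ideal, and $0\neq a\in\JJ$. For some $k$, an entry of
  $\psi^k(a)$ has non-zero constant term. Passing to the $(0,0)$ entry
  of a decomposition preserves the constant term and at least halves the
  degree. Increasing $k$, we may therefore assume that some entry is a
  non-zero scalar. Since $M_{m_k}(\KK_k)\le\psi^k(\AA)$, we get
  $M_{m_k}(\KK_k^2)\le\psi^k(\JJ)$. Now $\KK_k^2$ contains $\varpi_k^c$
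  for $c=4q_k+4$, so $\JJ$ contains $\varpi^{cN_k}$
  by~\eqref{eq:degree}. With Lemma~\ref{lem:infinite}, this shows that
  $\AA$ is just-infinite and prime.

  A PI algebra satisfies a multilinear identity involving the monomial
  $v_1\cdots v_r$, for some $r$. Take $k$ with $m_k>r$, and
  $a_1,\dots,a_r\in\KK_k$ with non-zero product. The identity fails on
  the matrices $v_i=e_{i,i+1}\otimes a_i$.

  If $\varpi$ is not radical, there is a simple module $V$ with
  $V\varpi=V$. No power of $\varpi$ annihilates $V$, so $V$ is faithful.
\end{proof}

Bergman showed that a graded algebra generated in degree $1$, whose
component of some degree $n\ge1$ has dimension at most $n$, has
Gelfand-Kirillov dimension at most $1$
\cite[Lemma~2.4 and Theorem~2.5]{KL}. Such an algebra is PI
by~\cite{SSW}. Consequently
\begin{equation}\label{eq:lower}
  \dim\AA(n)\ge n+1\quad\text{for all }n.
\end{equation}

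\subsection{Growth}
Set $C(\ell)=8\ell\,4^\ell$. Given $G\ge0$ and a non-zero form
$P=\sum c_{ijl}T_0^iT_1^jT_2^l$ of degree $D$ in commuting variables,
define the core
\[f_{P,G}=\sum_{i+j+l=D}c_{ijl}\;x^i\,y\,x^{G+j}\,y\,x^l.\]

\begin{lem}\label{lem:local}
  For $1\le n\le q_k$ we have $\dim\AA_k(n)\le2n+C(\ell_k)$. If
  $f_k=f_{P,G}$ with $\deg P=D$, and if $\theta>0$ satisfies
  $\theta G\ge2D(D+1)$ and $\theta H_k\ge C(\ell_k)$, then
  $\dim\AA_k(n)\le(2+\theta)n$ in the same range.
\end{lem}
\begin{proof}
  We drop the index $k$ from the data of the pattern. For a letter $z$,
  consider
  \[gzg=x^Hfx^H\,z\,x^Hfx^H.\]
  A \emph{window} is a polynomial
  $\sum_{|w|=n}\langle gzg,uwv\rangle w$, where $|u|+n+|v|=2q-1$. Its
  \emph{interval} is $\{|u|+1,\dots,|u|+n\}$. Let $W$ be the span of all
  windows, for both values of $z$. In Lemma~\ref{lem:block} we have
  $s\le1$, so every coefficient of every entry of $\psi(a)$, for
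  $a\in\FF(n)$, is the scalar product of $a$ with an element of $W$.
  Therefore $\dim\AA_k(n)\le\dim W$.

  Call an interval \emph{bad} if it contains part, but not all, of one
  of the two copies of $f$. There are at most $4\ell$ bad intervals.
  The polynomials $gxg,gyg$ have at most $2\cdot4^\ell$ monomials in
  total, so the windows with bad interval span at most $C(\ell)$
  dimensions.

  Every other window is a scalar multiple of the product of the letters
  and entire copies of $f$ that its interval contains. It contains at
  most one copy, because the two together stretch over $q+\ell>n$
  places. There are at most $n$ such products that involve the central
  letter $z=y$. The others are $x^n$, and the at most $n-1$ polynomials
  $x^ifx^j$ of degree $n$. This proves the first claim, and also the
  second if $n>H$.

  Assume then $f=f_{P,G}$ and $n\le H$. An interval that meets a copy of
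  $f$ lies within the corresponding copy of $g$. So $W$ is contained in
  the span of
  \begin{itemize}
  \item the $n+1$ words with at most one $y$;
  \item the at most $n-1$ polynomials $x^ifx^j$;
  \item the words with two $y$'s that appear in windows with bad
    interval.
  \end{itemize}
  Words of the third kind have the form $x^iyx^{G+j}yx^l$ with $j\le D$
  and $\min\{i,l\}<D$. There are none if $n\le G$, and at most
  $2D(D+1)\le\theta n$ if $n>G$.
\end{proof}

The next lemma says that the lower levels cost very little, provided the
cores are sparse.

\begin{lem}\label{lem:global}
  Let $0<\theta\le1$, and assume
  \begin{equation}\label{eq:sparse}
    \theta H_k\ge2^kC(\ell_k)\quad\text{for all }k.
  \end{equation}
  Suppose that, for some $k$ and $\alpha,\beta\ge0$, we have
  $\dim\AA_k(s)\le\alpha s+\beta$ whenever $1\le s\le q_k$. Then
  \[\dim\AA(n)\le(1+2\theta)\alpha n+(1+\theta)\beta N_k
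  \quad\text{for }N_k\le n\le N_{k+1}.\]
\end{lem}
\begin{proof}
  For any pattern, $\dim E_i=1$ unless $H<i<H+\ell$, and
  $1\le\dim E_i\le2^\ell$ always. For the pattern $g_t$ this gives
  \[\sum_i(\dim E_i)^2\le q_t+\ell_t4^{\ell_t}\le q_t(1+2^{-t-4}\theta).\]
  Write $N=N_k$, and let $\rho(p)\ge1$ be the number of indices of phase
  $p$. Multiplying over $t<k$, we get
  $\sum_p\rho(p)^2\le\exp(\theta/8)N\le(1+\theta)N$.

  For each phase $p$ write $p+n=s(p)N+p'$ with $0\le p'<N$. The map
  $p\mapsto p'$ is a permutation. Hence $\sum_ps(p)=n$, and
  $\sum_p\rho(p)\rho(p')\le(1+\theta)N$ by the Cauchy-Schwarz
  inequality. Moreover $1\le s(p)\le q_k$ and $s(p)\le2n/N$, so
  \[\sum_p\rho(p)\rho(p')s(p)=n+\sum_p\big(\rho(p)\rho(p')-1\big)s(p)
  \le(1+2\theta)n.\]
  Finally $\psi^k$ is injective, so~\eqref{eq:degree} gives
  $\dim\AA(n)\le\sum_p\rho(p)\rho(p')\dim\AA_k(s(p))$.
\end{proof}

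\subsection{Nillity}
Let $L$ be an extension of $\Bbbk$. A \emph{pair} over $L$ is an element
$(\xi,\eta)$ of $M_r(L)^2$, for some $r$. Set
\[Z(\xi,\eta)=\xi\otimes x+\eta\otimes y,\qquad
\Phi_k(\xi,\eta)=\big(\eta\,g_k(\xi,\eta),\;\xi\,g_k(\xi,\eta)\big).\]
We say that the pair \emph{dies from level $k$} if
$\Phi_l\cdots\Phi_k(\xi,\eta)=(0,0)$ for some $l\ge k$.

\begin{lem}\label{lem:dies}
  The matrix $Z(\xi,\eta)$ is nilpotent in $M_r(\AA_k\otimes L)$ if and
  only if $(\xi,\eta)$ dies from level $k$.
\end{lem}
\begin{proof}
  Write $Z=Z(\xi,\eta)$ and $q=q_k$. The non-zero blocks of $\psi_k(Z)$
  are at the places $(i,i+1)$, indices taken modulo $q$. Their product
  around the cycle, starting at $q-1$, is
  \[Z'=\xi g_k(\xi,\eta)\otimes y+\eta g_k(\xi,\eta)\otimes x
  =Z(\Phi_k(\xi,\eta))\in M_r(\AA_{k+1}\otimes L).\]
  So $(Z')^n=0$ implies $Z^{q(n+1)}=0$, and a pair that dies gives a
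  nilpotent matrix. Conversely $Z^n=0$ implies
  $(Z')^{\lceil n/q\rceil}=0$. Repeating, we reach a level at which the
  matrix is $0$, and then so is the pair, by Lemma~\ref{lem:infinite}.
\end{proof}

In a graded ring, a homogeneous element $Z$ of positive degree is
nilpotent as soon as $1-Z$ is invertible, since the components of the
inverse are the powers of $Z$. We use this below and
in~\S\ref{ss:proof}. Part (1) of the next statement rests on
Smoktunowicz's lemma from~\cite{B}; we include the argument.

\begin{prop}\label{prop:radical}\
  \begin{enumerate}
  \item $\varpi_k\otimes L$ is radical if and only if every pair over
    $L$ dies from level $k$.
  \item $\varpi_0\otimes L$ is radical if and only if
    $\varpi_1\otimes L$ is.
  \item If $\varpi\otimes L(t)$ is radical, for an indeterminate $t$,
    then $M_r(\varpi\otimes L)$ is nil for all $r$.
  \end{enumerate}
\end{prop}
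\begin{proof}
  We may assume $L=\Bbbk$.

  (1) If $\varpi_k$ is radical, then every $1-Z(\xi,\eta)$ is
  invertible, and Lemma~\ref{lem:dies} applies. Conversely, assume all
  pairs die, and take $a\in\FF$ of degree at most $n$ with
  $\varepsilon(a)=0$. Define a matrix $Z$ of linear forms, indexed by
  the words of length less than $n$, by $Z_{u,uz}=z$ if $|uz|<n$ and
  $Z_{u,\emptyset}=\sum_z\langle a,uz\rangle z$, the other entries being
  $0$. The paths from $\emptyset$ to their first return to $\emptyset$
  have total weight $a$. So $b=\sum_{i\ge0}(Z^i)_{\emptyset,\emptyset}$
  satisfies $b=1+ab$. By Lemma~\ref{lem:dies} the sum is finite in
  $\AA_k$. Thus $1-a$ is right invertible for all $a\in\varpi_k$.

  (2) If all pairs die from level $1$, they die from level $0$.
  Conversely, if $\varpi_0$ is radical, then so is its ideal
  $\psi_0^{-1}M_{d_0}(\KK_1)$, and hence $\KK_1$; and $\varpi_1/\KK_1$
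  is nilpotent.

  (3) Take $a\in M_r(\varpi)$, and let $J$ be the degree of the inverse
  of $1-ta$ in $M_r(\AA\otimes\Bbbk(t))$. The component of degree $j$ of
  this inverse is $\sum_{n\le j}t^n(a^n)_j$. Hence $(a^n)_j=0$ for all
  $n$ and all $j>J$, and so $a^{J+1}=0$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Countable fields}
Fix $e\in\{0,1\}$. We need patterns that kill any given pair of
transcendence degree $e$, while sparing one pair of transcendence degree
$e+1$.

\begin{lem}\label{lem:kill}
  Let $\trdeg_\Bbbk L\le e$ and $\xi\in M_r(L)$. There is a non-zero form
  $P\in\Bbbk[T_0,\dots,T_{e+1}]$ such that $f_{P,G}(\xi,\eta)=0$ for all
  $\eta\in M_r(L)$ and all $G\ge0$.
\end{lem}
\begin{proof}
  We may assume that $L$ is algebraically closed and $\xi$ is
  triangular. Any $e+2$ elements $\lambda_0,\dots,\lambda_{e+1}$ of $L$
  are a zero of a non-zero form over $\Bbbk$. Indeed either
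  $\lambda_0=0$, or the $e+1$ ratios $\lambda_i/\lambda_0$ are
  algebraically dependent. Multiply together such forms, one for each
  $(e+2)$-tuple of eigenvalues of $\xi$. The product takes a nilpotent
  value on the commuting triangular matrices
  \[T_0=\xi\otimes1\otimes1,\qquad T_1=1\otimes\xi\otimes1,\qquad
  T_2=1\otimes1\otimes\xi.\]
  So a power $P$ of it vanishes on them, that is,
  $\sum c_{ijl}\,\xi^i\otimes\xi^j\otimes\xi^l=0$. Apply the $L$-linear
  map $A\otimes B\otimes C\mapsto A\eta\,\xi^GB\eta\,C$.
\end{proof}

Let $\nu:\Bbbk(t_0,\dots,t_e)^\times\to\Z^{e+1}$ be the valuation that
sends a polynomial to its lexicographically least exponent vector. Index
$3\times3$ matrices by $\Z/3$. We call a pair $(\xi,\eta)$ of such
matrices over $\Bbbk(t_0,\dots,t_e)$ \emph{cyclic} if
\begin{itemize}
\item $\xi=\diag(\lambda_0,\lambda_1,\lambda_2)$ is invertible, and any
  $e+2$ of the three points $\nu(\lambda_a)\in\Q^{e+1}$ are affinely
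  independent;
\item for some $c=\pm1$, the non-zero entries of $\eta$ are exactly those
  at the places $(a,a+c)$.
\end{itemize}
Let $\pi_*$ be the cyclic pair in which $\eta$ is a permutation matrix of
order $3$, and $\xi=\diag(1,t_0,t_0^2)$ if $e=0$, while
$\xi=\diag(1,t_0,t_1)$ if $e=1$.

\begin{lem}\label{lem:survive}
  Let $(\xi,\eta)$ be cyclic, let $P\in\Bbbk[T_0,\dots,T_{e+1}]$ be a
  non-zero form, and let $G\ge0$. Set $g=x^Hf_{P,G}x^H$. Then
  $(\eta g(\xi,\eta),\xi g(\xi,\eta))$ is cyclic for all but finitely
  many $H$.
\end{lem}
\begin{proof}
  The matrix $F=f_{P,G}(\xi,\eta)$ vanishes outside the entries
  \[F_{a,a+2c}=P(\lambda_a,\lambda_{a+c},\lambda_{a+2c})\,
  \lambda_{a+c}^G\,\eta_{a,a+c}\,\eta_{a+c,a+2c}.\]
  These are non-zero: by affine independence, the terms of the form $P$
  take pairwise distinct valuations. So $\xi^{H+1}F\xi^H$ has the
  required shape, with $-c$ in place of $c$. The matrix
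  $\eta\xi^HF\xi^H$ is diagonal, with entries
  $\lambda'_a=\eta_{a,a+c}\lambda_{a+c}^HF_{a+c,a}\lambda_a^H$. Setting
  $\sigma=\sum_a\nu(\lambda_a)$, we have
  \[\nu(\lambda'_a)=H\big(\sigma-\nu(\lambda_{a-c})\big)+b_a,\]
  with $b_a$ independent of $H$. The affine independence of $e+2$ of
  these points is expressed by a determinant. It is a polynomial in $H$,
  whose coefficient of $H^{e+1}$ is, up to sign, the corresponding
  determinant for the points $\nu(\lambda_{a-c})$, and so is non-zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:proof}
Choose a rational number $\theta\in(0,1]$ with
$(1+2\theta)(2+\theta)\le2+\delta$. Let $\Omega$ be an algebraic closure
of $\Bbbk_e=\Bbbk(t_1,\dots,t_e)$, where $\Bbbk_0=\Bbbk$. It is
countable, so we may list all pairs over $\Omega$ as
$\pi_1,\pi_2,\dots$.

We first define $g_1,g_2,\dots$, and choose $g_0$ last. Suppose that
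$g_1,\dots,g_{k-1}$ are defined, and that
$\Phi_{k-1}\cdots\Phi_1(\pi_*)$ is cyclic. Make three choices in turn:
\begin{itemize}
\item a form $P$, of degree $D$ say, given by Lemma~\ref{lem:kill} for
  the first matrix of the pair $\Phi_{k-1}\cdots\Phi_1(\pi_k)$;
\item an integer $G$ with $\theta G\ge2D(D+1)$, which determines
  $f_k=f_{P,G}$;
\item an integer $H_k$ satisfying~\eqref{eq:sparse} and such that
  $\Phi_k\cdots\Phi_1(\pi_*)$ is cyclic, as allowed by
  Lemma~\ref{lem:survive}.
\end{itemize}
Then $\Phi_k\cdots\Phi_1(\pi_k)=(0,0)$. Thus every pair over $\Omega$
dies from level $1$, whereas $\pi_*$ does not.

Set $\RR=\varpi_1\otimes\Bbbk_e$. By Lemma~\ref{lem:dies}, the
homogeneous matrix $Z(\pi_*)\in M_3(\RR[t_0])$ is not nilpotent, so
$\RR[t_0]$ is not radical. Krempa~\cite{K} proved that a polynomial ring
$\RR[t]$ is radical if and only if $M_r(\RR)$ is nil for all $r$. Fix
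therefore $r_0$ such that $M_{r_0}(\RR)$ is not nil. Take $f_0=y^2$,
which is $f_{P,G}$ for $P=1$ and $G=0$, and take $H_0\ge r_0$
satisfying~\eqref{eq:sparse}. This completes the construction.

Claim (1) follows from~\eqref{eq:lower} and
Lemmas~\ref{lem:local} and~\ref{lem:global}, with $\alpha=2+\theta$ and
$\beta=0$. Claim (2) is Proposition~\ref{prop:branch}, and claim (3) is
Theorem~\ref{thm:ji}.

We turn to (4). If $\trdeg_\Bbbk L\le e$, then $L$ embeds in $\Omega$
over $\Bbbk$, so $\varpi\otimes L$ is radical by
Proposition~\ref{prop:radical}(1,2). If $\trdeg_\Bbbk L<e$, this applies
also to $L(t)$, and Proposition~\ref{prop:radical}(3) shows that all
$M_r(\varpi\otimes L)$ are nil.

If $\trdeg_\Bbbk L=e$, then $L$ contains a copy of $\Bbbk_e$. A power of
a non-nilpotent element of $M_{r_0}(\RR)$ lies in
$M_{r_0}(\KK_1\otimes L)$. This ring embeds in $\varpi\otimes L$, by
Proposition~\ref{prop:branch} and because $d_0\ge r_0$. So
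$\varpi\otimes L$ contains a non-nilpotent element $a$. An algebraic
relation for $a$ could be written $a^j(1+b)=0$ with
$b\in\varpi\otimes L$, and $1+b$ is invertible. Hence $a$ is
transcendental, and so is the unit $1+a$.

If $\trdeg_\Bbbk L>e$, we may regard $\pi_*$ as a pair over $L$. Then
$\varpi\otimes L$ is not radical, by
Proposition~\ref{prop:radical}(1,2), and $\AA\otimes L$ is primitive by
Theorem~\ref{thm:ji}.

For (5), a computable field has a computable algebraic
closure~\cite{R}, so we may compute in $\Omega$ and enumerate the $\pi_k$
effectively. A form $P$ that vanishes on the three matrices in the proof
of Lemma~\ref{lem:kill} can be found by search, as can $G$ and $H_k$.
The pattern $g_0$ is a finite datum, so the sequence $(g_k)$ is
computable. If $a\in\FF$ has degree at most $N_k$, the entries of
$\psi^k(a)$ have degree at most $1$. By Lemma~\ref{lem:infinite}, $a$
vanishes in $\AA$ if and only if these entries vanish in $\FF$.\qed

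\subsection{Arbitrary fields}\label{ss:all}
\begin{proof}[Proof of Theorem~\ref{thm:all}]
  For $k\ge0$ take the core
  \[f_k=\sum_{\sigma\in S_{k^2+1}}\sgn(\sigma)\,
  x^{\sigma(1)}y\,x^{\sigma(2)}y\cdots x^{\sigma(k^2+1)}y.\]
  Its value on a pair $(\xi,\eta)$ is an alternating multilinear
  function of $\xi,\xi^2,\dots,\xi^{k^2+1}$, so it vanishes on matrices
  of size at most $k$. Whatever the $H_k$, every pair over every
  extension of $\Bbbk$ therefore dies from level $0$. By
  Proposition~\ref{prop:radical}, all $M_r(\varpi\otimes L)$ are nil.
  Properties (2) and (3) hold for any sequence of patterns.

  Choose the $H_k$ in turn, so large that~\eqref{eq:sparse} holds with
  $\theta=\frac14$ and that $\omega(N_{k+1})\ge2C(\ell_{k+1})$.
  Lemmas~\ref{lem:local} and~\ref{lem:global} give
  \[\dim\AA(n)\le3n+\omega(N_k)N_k\quad\text{for }N_k\le n\le N_{k+1},\ k\ge1,\]
  which is $O(n\,\omega(n))$. Summing, we get for $n=N_{k+1}$
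  \[\sum_{i\le n}\dim\AA(i)\le2^{N_k}+\tfrac32n(n+1)+\omega(N_k)N_k\,n.\]
  This is at most $2n^2$ if $H_k$ was taken large enough.
\end{proof}

\subsection{Periodic sequences}
A periodic sequence of patterns defines a regular branch algebra, which
is the kind of self-similarity studied in~\cite{B}. Over a finite field,
such a sequence cannot produce the dependence on $L$ seen in
Theorem~\ref{thm:main}(4). The argument is that of Borisov and
Sapir~\cite{BS} on quasi-fixed points.

\begin{prop}\label{prop:periodic}
  Let $\Bbbk$ be finite and let $(g_k)$ be periodic. If $\varpi$ is
  radical, then $\varpi\otimes L$ is nil for every extension $L/\Bbbk$.
\end{prop}
\begin{proof}
  A finite extension of $\Bbbk$ embeds in a matrix ring over $\Bbbk$, so
  every pair over $\overline\Bbbk$ dies from level $0$. Fix $r$, and let
  $\Phi$ be the composition of the $\Phi_k$ over one period. It is a
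  polynomial self-map of affine space of dimension $n=2r^2$. Let $Q$ be
  a power of $\#\Bbbk$ exceeding the degrees of $\Phi$ and $\Phi^n$, and
  set
  \[\RR=\Bbbk[z_1,\dots,z_n]\big/\big(z_i^Q-\Phi(z)_i:\,1\le i\le n\big).\]
  The $Q^n$ monomials with all exponents less than $Q$ form a basis of
  $\RR$, and $\Phi^j(z)_i=z_i^{Q^j}$ in $\RR$ for all $j$. Since all
  pairs die, the only $\overline\Bbbk$-point of $\RR$ is the origin. So
  the $z_i$ are nilpotent in $\RR$, and $\Phi^n(z)_i=z_i^{Q^n}=0$ there.
  By the choice of $Q$, the map $\Phi^n$ is identically zero. Hence all
  pairs over all extensions die, and Proposition~\ref{prop:radical}
  applies.
\end{proof}

\begin{question}
  Is there an infinite-dimensional, finitely generated nil algebra of
  quadratic growth over an uncountable field? Is there one, over some
  field, that is regular branch in the sense of~\cite{B}?
\end{question}

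\begin{thebibliography}{99}
\bibitem{B} L.~Bartholdi, \emph{Branch rings, thinned rings, tree
  enveloping rings}, Israel J. Math. \textbf{154} (2006), 93--139.

\bibitem{BS} A.~Borisov and M.~Sapir, \emph{Polynomial maps over finite
  fields and residual finiteness of mapping tori of group
  endomorphisms}, Invent. Math. \textbf{160} (2005), 341--356.

\bibitem{Go} E.~S.~Golod, \emph{On nil-algebras and finitely
  approximable $p$-groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28}
  (1964), 273--276.

\bibitem{Gr} R.~I.~Grigorchuk, \emph{Degrees of growth of finitely
  generated groups and the theory of invariant means}, Izv. Akad. Nauk
  SSSR Ser. Mat. \textbf{48} (1984), 939--985.

\bibitem{Gu} V.~Gubarev, \emph{Two-generated algebras of
  Gelfand-Kirillov dimension two: a nil algebra and an algebra without
  maximal nilpotent ideals}, arXiv:2612.50077.

\bibitem{KL} G.~R.~Krause and T.~H.~Lenagan, \emph{Growth of algebras
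  and Gelfand-Kirillov dimension}, revised edition, Amer. Math. Soc.,
  2000.

\bibitem{K} J.~Krempa, \emph{Logical connections between some open
  problems concerning nil rings}, Fund. Math. \textbf{76} (1972),
  121--130.

\bibitem{LS} T.~H.~Lenagan and A.~Smoktunowicz, \emph{An infinite
  dimensional affine nil algebra with finite Gelfand-Kirillov
  dimension}, J. Amer. Math. Soc. \textbf{20} (2007), 989--1001.

\bibitem{LSY} T.~H.~Lenagan, A.~Smoktunowicz and A.~A.~Young, \emph{Nil
  algebras with restricted growth}, Proc. Edinb. Math. Soc. \textbf{55}
  (2012), 461--475.

\bibitem{R} M.~O.~Rabin, \emph{Computable algebra, general theory and
  theory of computable fields}, Trans. Amer. Math. Soc. \textbf{95}
  (1960), 341--360.

\bibitem{SSW} L.~W.~Small, J.~T.~Stafford and R.~B.~Warfield,
  \emph{Affine algebras of Gelfand-Kirillov dimension one are PI}, Math.
  Proc. Cambridge Philos. Soc. \textbf{97} (1985), 407--414.

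\bibitem{SB} A.~Smoktunowicz and L.~Bartholdi, \emph{Jacobson radical
  non-nil algebras of Gel'fand-Kirillov dimension $2$}, Israel J. Math.
  \textbf{194} (2013), 597--608.

\bibitem{SY} A.~Smoktunowicz and A.~A.~Young, \emph{Jacobson radical
  algebras with quadratic growth}, Glasgow Math. J. \textbf{55A} (2013),
  135--147.

\bibitem{Z} D.~Zheng, \emph{The Kurosh problem at Gelfand-Kirillov
  dimension two: nil algebras over arbitrary fields}, preprint (2026),
  doi:10.13140/RG.2.2.14257.34406.
\end{thebibliography}
\end{document}
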